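\documentclass[preprint,12pt]{elsarticle}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newdefinition{rem}{Remark}
\newdefinition{defi}{Definition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{frontmatter}

\title{Real analytic non integrability of the $3$ body problem\\ at negative energy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Newtonian $3$ body problem has no non constant real analytic first integral on any connected component of a level $(H,C)=(H_0,C_0)$ of energy and angular momentum with $H_0<0$. The three positive masses are arbitrary. The value $C_0$ is arbitrary in the plane, and non zero in space. For $C_0\neq0$, the condition on the energy is optimal. The proof extends a real first integral to a complex domain near infinity, where the Stokes phenomenon forces it to be constant.
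\end{abstract}

\begin{keyword}
three body problem \sep real analytic first integrals \sep parabolic orbits \sep Stokes phenomenon
\end{keyword}

\end{frontmatter}

\section{Introduction}

The modern non integrability proofs for the $3$ body problem \cite{Ts,BW,MP} rest on the theories of Ziglin \cite{Zi} and Morales--Ramis \cite{MR}. They follow a homographic orbit in complex time, and so they apply to first integrals which are meromorphic along this complex curve. A real analytic first integral is only holomorphic on a possibly very thin neighbourhood of the real phase space, and these proofs do not exclude it.

\begin{defi}
Consider three positive masses in $\mathbb{R}^d$, $d=2$ or $3$, with center of mass at rest at the origin. The level $\Sigma(H_0,C_0)$ is the set of real states without collision, with energy $H_0$ and angular momentum $C_0$, at which the differentials of $H$ and of the components of $C$ are independent. It is a real analytic manifold. A first integral on the level is a function which is constant along its orbits.
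\end{defi}

Integrability on a fixed level was studied by Combot \cite{Co} for equal masses. For complex levels, the general result is the following.

\begin{thm}(Maciejewski, Przybylska, Combot \cite{MPC})
For $n\geq3$ positive masses and $(H_0,C_0)\neq(0,0)$, the planar $n$ body problem restricted to the complex level $(H,C)=(H_0,C_0)$ has no complete system of commuting first integrals rational in the positions, momenta and mutual distances.
\end{thm}

In this article we consider the real problem for three bodies, and we exclude even a single first integral. Our results are summarized in the following table, valid for all positive masses.
\begin{center}
\begin{tabular}{|c|c|c|}\hline
Dimension&Level&Real analytic first integrals\\\hline
$d=2$&$H_0<0$&locally constant\\\hline
$d=3$&$H_0<0,\ C_0\neq0$&locally constant\\\hline
$d=2,3$&$H_0\geq0,\ C_0\neq0$&non constant ones exist\\\hline
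\end{tabular}
\end{center}
The first two lines are the main theorem.

\begin{thm}\label{main}
Let $m_1,m_2,m_3>0$ and $H_0<0$. If $d=3$, suppose that $C_0\neq0$. Then every real analytic first integral on a connected component of $\Sigma(H_0,C_0)$ is constant.
\end{thm}

In particular, every real analytic first integral of the planar or spatial $3$ body problem, in the center of mass frame, is functionally dependent on $H$ and $C$. The case $d=3$, $C_0=0$ has to be removed, because the motion then stays in a plane and this plane is a first integral. The last line of the table is an elementary consequence of classical results (Theorem~\ref{positive}).

The theorem of Bruns \cite{Br} concerns algebraic first integrals. That of Poincar\'e \cite{Po} concerns first integrals depending analytically on small masses, and gives no conclusion for given masses. The known real obstructions come from symbolic dynamics, which has been constructed in limiting regimes: a small mass \cite{Al,Mos}, a small angular momentum \cite{Moe}, or a large angular momentum \cite{GMPS}. On a general level there is no small parameter, since a body coming from infinity interacts strongly with the binary formed by the other two.

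Our proof never follows an orbit through this interaction. It has three steps.
\begin{itemize}
\item A distant body on an almost parabolic ellipse goes away and comes back. A first integral $F$ is analytic at both ends of this excursion, and this makes it holomorphic on a large complex domain around the apocenter.
\item The complex orbits in this domain escape to infinity in both directions of time. A uniqueness theorem for bounded holomorphic functions shows that $F$ depends only on their future limit, and also only on their past limit.
\item This double property implies an analytic identity which does not involve $F$. We continue the identity to a complex part of the same level where the interaction is weak, and we check there that it is false.
\end{itemize}
The use of almost parabolic excursions comes from \cite{Al,Mos,McG}. The difference between the two limits is a nonlinear Stokes phenomenon, of the kind studied in \cite{Vo,MaRa}, and it plays here the role that monodromy has in \cite{Zi}. The last computation is of Poincar\'e--Melnikov type.

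Let us first recall why it is enough to study states with a distant body. This is part of the classical description of the levels \cite{Sm,MMW}. We write $U$ for the force function, $I$ for the moment of inertia and $r_{ij}$ for the mutual distances.

\begin{thm}\label{comp}
Under the hypotheses of Theorem~\ref{main}, each connected component of $\Sigma(H_0,C_0)$ contains, for some numbering of the bodies, all the states of the level with $r_{12}/r_{13}$ small enough.
\end{thm}

\begin{proof}
Let $d=2$. The states with $U+H_0>C_0^2/(2I)$ are dense in the level, and they form a bundle of $2$-spheres over the configurations satisfying this inequality. For a given shape, the possible sizes form an interval, which is non empty exactly when $U\sqrt I>|C_0|\sqrt{2|H_0|}$. On the sphere of shapes, the critical points of $U\sqrt I$ are the saddles of Euler and the minima of Lagrange, so there is no local maximum. Each component of the set of possible shapes therefore contains a punctured neighbourhood of a binary collision.

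Let $d=3$, and let $\mathcal I$ be the inertia tensor. The non collinear states with $U+H_0>\frac12C_0\cdot\mathcal I^{-1}C_0$ are dense and again form a bundle of $2$-spheres. The largest moment of inertia of a triangle is the one about its normal. So we can rotate the triangle, without increasing $C_0\cdot\mathcal I^{-1}C_0$, until its plane is orthogonal to $C_0$. This preserves the distances and brings us to the planar case.
\end{proof}

\section{Orbits with a distant body}

We take the total mass and the gravitational constant equal to $1$. Let $x$ be the vector from the first body to the second, and $y$ the vector from their center of mass to the third. We put
$$r=\sqrt{y\cdot y},\quad u=\frac yr,\quad \mu_1=\frac{m_1m_2}{m_1+m_2},\quad \mu_2=m_3(m_1+m_2).$$
The scalar product is bilinear, also for complex vectors. The Hamiltonian is
$$H=H_1+\mu_2\varepsilon+W,\qquad \varepsilon=\tfrac12\,\dot y\cdot\dot y-\frac1r,$$
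where $H_1$ is the Kepler energy of the binary. For $x,u$ complex and bounded and $|r|$ large, $W$ is holomorphic and
\begin{equation}\label{quad}
W=\frac{\mu_1m_3}{2}\,\frac{Q}{r^3}+O(r^{-4}),\qquad Q=x\cdot x-3(x\cdot u)^2 .
\end{equation}

We use the canonical osculating elements of the two Kepler problems. For the inner one, $\lambda$ is the mean anomaly and $L$ the conjugate action. For the outer one, $\tau$ is the time since the pericenter, conjugate to $\mu_2\varepsilon$. The remaining elements are the angular momenta $\ell$ (inner) and $G$ (outer) and the directions of the two pericenters. They commute with $L,\lambda,\varepsilon,\tau$, and on the level they satisfy $\ell+G=C_0$.

Let $\gamma$ be local analytic coordinates for these remaining elements near a real point $\gamma_0$. We choose $\gamma_0$ such that $G\neq0$, the inner orbit of energy $H_0$ has eccentricity in $(0,1)$, and, if $d=3$, $\ell$ is not parallel to the direction of the outer pericenter. The variable $\gamma$ will stay in a small complex ball around $\gamma_0$.

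For $\varepsilon$ and $W$ small, the equation $H=H_0$ determines $L$. Let $\omega(\varepsilon)$ be the inner mean motion at the energy $H_0-\mu_2\varepsilon$, and put
$$\vartheta=\omega(\varepsilon)\tau,\qquad \nu=\frac{(-2\varepsilon)^{3/2}}{\omega(\varepsilon)},\qquad M=\nu\vartheta .$$
Then $(\lambda,\vartheta,\varepsilon,\gamma)$ are coordinates on the level, and $M$ is the outer mean anomaly. We always consider $\nu$ and $M$ together with their arguments, with $\arg\nu=0$ for $\varepsilon<0$, so that $\nu$ determines $\varepsilon$. From now on $\lambda$ is the independent variable. \textbf{It always remains real}, while the other variables may be complex.

\begin{defi}
Let $\kappa>0$. We say that $M$ is $\kappa$-admissible if $|M-2\pi|\geq\kappa$ and if either $0\leq\arg M\leq2\pi$, or $|M|\leq3\pi/2$ and $|\arg M|\leq1$. The value $M=0$, which occurs for $\nu=0$ and $\vartheta>0$, is also allowed.
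\end{defi}

For $\Im E>0$, put $b=\arccos(\Im E/\sinh\Im E)\in(0,\pi/2)$. The function $E-\sin E$ is real and monotone on the curves $\Re E=\pm b$ and $\Re E=2\pi-b$. It maps $\{b<\Re E<2\pi-b\}$ conformally onto the upper half plane, and $\{|\Re E|<b\}$ onto the lower half plane. Thus the solution of $E-\sin E=M$ which behaves like $(6M)^{1/3}$ near $0$ is defined for all $\kappa$-admissible $M$. It satisfies $|\Re E|\leq2\pi$ and stays away from $\pm2\pi$. We use the corresponding branch of the outer Kepler motion.

\begin{thm}\label{field}
For every $\kappa>0$ there exist $c,K>0$ with the following property. Suppose that $|\nu|\leq c$, $|\vartheta|\geq K$ and that $\nu\vartheta$ is $\kappa$-admissible. Then, on the polydisc centered at $(\vartheta,\varepsilon,\gamma)$ with radii
\begin{equation}\label{radii}
c|\vartheta|,\qquad c\big(|\varepsilon|+|\vartheta|^{-2/3}\big),\qquad c,
\end{equation}
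the equations of motion are holomorphic and satisfy
\begin{equation}\label{eqs}
\frac{d\vartheta}{d\lambda}=1+O(|\vartheta|^{-4/3}),\qquad
\frac{d\varepsilon}{d\lambda}=O(|\vartheta|^{-3}),\qquad
\frac{d\gamma}{d\lambda}=O(|\vartheta|^{-2}).
\end{equation}
\end{thm}

\begin{proof}
Put $s^2=-2\varepsilon$, $j=|G|/\mu_2$ and $e^2=1-s^2j^2$. In the orthonormal frame $P,P'$ attached to the pericenter, the outer motion is
$$s^3\tau=E-e\sin E,\quad s^2r=1-e\cos E,\quad s^2y=(\cos E-e)P+sj\sin E\,P'.$$
With $\chi=E/s$, the functions $\tau,r,y$ are holomorphic in $(\chi,\varepsilon,j)$ as long as $e$ is near $1$, including at $\varepsilon=0$, and $\partial_\chi\tau=r$. We claim that on a polydisc \eqref{radii}, $y$ is holomorphic, $u$ is bounded and $|r|\geq c|\tau|^{2/3}$.

Fix $R$ large. If $|M|\leq R$, we use the scaling of the Kepler problem to reduce to $|\tau|=1$. Then $j$ becomes $O(K^{-1/3})$. For $j=0$, the possible values of $(\tau,\varepsilon,\chi)$ lie in a compact set on which $r\neq0$, and the claim follows from the implicit function theorem. If $|M|\geq R$, then $\Im E$ is large and $\Re E$ is bounded. Kepler's equation remains solvable near $E$ after small relative changes of $M$ and $e$, and $|r|$ is comparable to $|M/s^2|$, that is to $|M|^{1/3}|\tau|^{2/3}$. This proves the claim.

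By \eqref{quad}, $W=O(|\tau|^{-2})$. The Cauchy inequalities on a smaller polydisc give $\partial_\varepsilon W=O(|\tau|^{-4/3})$, $\partial_\tau W=O(|\tau|^{-3})$, and $O(|\tau|^{-2})$ for the other derivatives. Hamilton's equations read $\dot\tau=1+\partial_\varepsilon W/\mu_2$, $\dot\varepsilon=-\partial_\tau W/\mu_2$, $\dot\gamma=O(|\tau|^{-2})$ and $\dot\lambda=\omega(\varepsilon)+O(|\tau|^{-2})$. This gives \eqref{eqs}.
\end{proof}

\begin{thm}\label{integ}
Let $J$ be a real interval, and let $\lambda_*$ be a point of $J$ or an end of $J$, possibly infinite. Let $(z,\nu,\gamma)$ be such that $\nu(z+\lambda)$ is $\kappa$-admissible for $\lambda\in J$. Suppose that one of the following holds.
\begin{itemize}
\item[(a)] $|z+\lambda|$ is increasing on $J$ and at least $K$, and $\lambda_*=\sup J$.
\item[(b)] $|z+\lambda|\geq\kappa/|\nu|$ on $J$.
\end{itemize}
If $K$ is large and $|\nu|$ is small, depending on $\kappa$, there is a solution on $J$ for which $(\vartheta-\lambda,\varepsilon,\gamma)$ tends to $(z,\varepsilon(\nu),\gamma)$ as $\lambda\to\lambda_*$. These three quantities differ from their values at $\lambda_*$ by
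\begin{equation}\label{dev}
O(m^{-1/3}),\qquad O(m^{-2}),\qquad O(m^{-1}),
\end{equation}
where $m=m(\lambda)$ is the minimum of $|z+\cdot|$ between $\lambda$ and $\lambda_*$. The solution is unique with these properties. For $\nu\neq0$, it depends holomorphically on the values at $\lambda_*$ in a polydisc of radii $c\min_J|z+\lambda|$, $c|\varepsilon|$, $c$.
\end{thm}

\begin{proof}
We write \eqref{eqs} as an integral equation starting from $\lambda_*$. The continuous paths which stay in the polydiscs \eqref{radii} centered at $(z+\lambda,\varepsilon(\nu),\gamma)$ form the unit ball of a weighted supremum norm. For $p>1$, the integral of $|z+\cdot|^{-p}$ between $\lambda$ and $\lambda_*$ is $O(m^{1-p})$. So the integral operator produces deviations of size \eqref{dev}.

These deviations are small compared with \eqref{radii}. In case (a) this is because $m=|z+\lambda|\geq K$. In case (b) it is because $m$ is large and $m^{-2}=O(|\nu|^2)=o(|\varepsilon|)$. The operator is holomorphic and sends the unit ball into a small ball, so by the Cauchy inequalities it is a contraction of the ball of radius $1/2$. The same holds, holomorphically, for data in the stated polydisc.
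\end{proof}

When $\lambda_*=+\infty$, we call $(z,\nu,\gamma)$ the \emph{final data} of the solution. Exchanging the past and the future gives the corresponding statements for the next pericenter, with $\vartheta$ replaced by $\vartheta'=\vartheta-2\pi/\nu$.

\section{Complex extension of a real first integral}

Let $F$ be a real analytic first integral on a component of the level. By Theorem~\ref{comp}, we may suppose that it is defined at all the real states considered below. It extends to a holomorphic first integral on some complex neighbourhood $\mathcal N$ of the component. We know nothing about the size of $\mathcal N$.

Let $S$ be the section $\lambda=0\bmod2\pi$ of the complex level. Near the apocenter $M=\pi$, we use the coordinates $(M,\nu,\gamma)$ on $S$.

\begin{thm}\label{cross}
There exists $\kappa_1>0$ such that $F$ extends to a bounded holomorphic function on the subset of $S$ given by
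$$B=\{|M-\pi|<\kappa_1,\ |\arg\nu|<\kappa_1,\ 0<|\nu|<\kappa_1,\ |\gamma-\gamma_0|<\kappa_1\}.$$
\end{thm}

\begin{proof}
Let $\nu_0>0$ be small. We work where $|M-\pi|$, $|\nu/\nu_0-1|$ and $|\gamma-\gamma_0|$ are less than a small fixed constant. No constant below depends on $\nu_0$.

Take such a point with $|\Im\vartheta|\leq1$. By Theorem~\ref{integ}(a) with $\kappa=1$, we can follow its orbit backwards until $\Re\vartheta$ is near a fixed large number $\vartheta_1$. For a locally fixed stopping time, the coordinates of the end point are bounded holomorphic functions of $(\vartheta,\nu/\nu_0,\gamma)$ on polydiscs of fixed size. For real arguments they are real, and the end point lies in a fixed compact subset of the real level. By the Cauchy inequalities, there is $\delta>0$ such that the end point lies in a fixed compact subset of $\mathcal N$ whenever
\begin{equation}\label{slab}
|\Im\vartheta|<\delta,\qquad|\Im\nu/\nu_0|<\delta,\qquad|\Im\gamma|<\delta .
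\end{equation}
The value of $F$ at the end point is then a bounded holomorphic extension of $F$ to the region \eqref{slab}. Following the orbits forwards towards the next pericenter, we obtain in the same way a bounded extension to the region \eqref{slab} with $\vartheta'$ in place of $\vartheta$.

Now put $Z=\nu_0\vartheta$ and $Z'=\nu_0\vartheta'$. We have
$$\frac{\nu_0}{\nu}=\frac{Z-Z'}{2\pi},\qquad M=\frac{2\pi Z}{Z-Z'} .$$
Consider $F$ on a fixed real cube in the variables $(Z,Z',\gamma)$, centered at $(\pi,-\pi,\gamma_0)$. When $Z$ is real, so is $\vartheta$, and the first extension continues $F$ in $Z'$ and in each $\gamma_i$ to a complex neighbourhood of fixed size. When $Z'$ is real, the second extension continues $F$ in $Z$.

We apply Bernstein's theorem on separate analyticity \cite{Be}, whose proof is short. Expand $F$ in Chebyshev polynomials of its $N$ variables. The coefficient of index $(n_1,\dots,n_N)$ is $O(\rho^{-n_i})$ for each $i$, with a fixed $\rho>1$. It is therefore $O(\rho^{-(n_1+\dots+n_N)/N})$. So the series converges and is bounded on a complex neighbourhood of the cube, both uniformly in $\nu_0$.

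The extensions for different $\nu_0$ coincide at real points, and they glue to a function on a set $B$.
\end{proof}

We take $\kappa_1$ small compared with $\delta$. By the identity theorem, this extension is invariant under the return map to $S$, and it agrees with the two extensions used in the proof.

\begin{thm}\label{both}
Put $\theta=\kappa_1/20$, and let $\nu>0$ be small. Near the point
$$p_\nu=(\pi+\tfrac32i\theta,\ \nu,\ \gamma_0)\in B,$$
the solutions are defined for all real $\lambda$. On this neighbourhood, $F$ is a function of the limit of $(\varepsilon,\gamma)$ as $\lambda\to+\infty$. It is also a function of the limit of $(\varepsilon,\gamma)$ as $\lambda\to-\infty$.
\end{thm}

\begin{proof}
The first assertion follows from Theorem~\ref{integ}(b). For the second, we express $F$ in terms of the final data $(z,\nu,\gamma)$ on two regions, and we show that it does not depend on $z$.

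\smallskip
\noindent\emph{A wide strip.} Put $\phi=\arg\nu$ and $\sigma=|\nu|\Im z$, and suppose that
\begin{equation}\label{region}
0\leq\phi\leq\theta,\qquad\theta-2\phi\leq\sigma\leq2\theta .
\end{equation}
The half line $\nu(z+\lambda)=e^{i\phi}(t+i\sigma)$, $t\geq3$, lies in $\Im M\geq\theta/2$. So Theorem~\ref{integ}(b) gives a solution with these final data. It crosses $B$ when $t$ is near $\pi$. Let $f(z,\nu,\gamma)$ be the value of $F$ at such a crossing. This function is well defined, bounded and $2\pi$-periodic in $z$. It is holomorphic on the polydiscs given by Theorem~\ref{integ} around the points of \eqref{region}, which we shrink by a fixed factor if needed.

For $\phi=\theta$, the region contains the strip $|\Im z|\leq\theta/|\nu|$. Hence the Fourier coefficients of $f$ in $z$ satisfy
\begin{equation}\label{decay}
|f_k(\nu,\gamma)|\leq Ke^{-|k|\theta/|\nu|}\qquad\hbox{for }\arg\nu=\theta .
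\end{equation}

\smallskip
\noindent\emph{A wide sector.} Now let $z$ and $\gamma$ be real, and let $\theta\leq\arg\nu\leq\theta+\pi$. Theorem~\ref{integ}(a) gives a solution with these final data for $z+\lambda\geq\vartheta_2$, where $\vartheta_2$ depends only on $\theta$.

As $\nu\to0$ in this sector, the solution converges on compact intervals to the solution with final data $(z,0,\gamma)$. Indeed, the family is equicontinuous, and by dominated convergence each of its limits solves the integral equation for $\nu=0$. The convergence is uniform in $z$ and $\gamma$. The limit is a real parabolic orbit, by uniqueness. Therefore, for small $|\nu|$, the solution is at $z+\lambda=\vartheta_2$ in a fixed compact subset of $\mathcal N$. The value $\tilde f(z,\nu,\gamma)$ of $F$ at this point is bounded, $2\pi$-periodic in $z$, and holomorphic in $\nu$ on the closed sector.

On the ray $\arg\nu=\theta$ we have $\tilde f=f$ for small $|\nu|$. Indeed, by \eqref{dev} the solution crosses $B$ inside the region \eqref{slab}, with $\nu_0=|\nu|$. There $F$ was defined by following this same solution back to $\Re\vartheta\simeq\vartheta_1$. Between $\vartheta_1$ and $\vartheta_2$ the solution is close to the real parabolic orbit, so it stays in $\mathcal N$ and $F$ is constant along it.

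\smallskip
\noindent\emph{Conclusion.} Let $k\neq0$. As a function of $w=e^{i\theta}/\nu$, the $k$-th Fourier coefficient of $\tilde f$ is bounded and holomorphic on a set $\{|w|\geq R,\ \Im w\leq0\}$. By \eqref{decay}, it decays exponentially on the positive axis. The map $w\mapsto w+R^2/w$ sends this set onto a half plane. A non zero bounded holomorphic function $h$ on a half plane satisfies
$$\int_{\mathbb R}\frac{\log|h(t)|}{1+t^2}\,dt>-\infty$$
on the boundary \cite[Chapter III]{Ko}. So the coefficient vanishes identically.

Thus $\partial_zf=0$ for $\arg\nu=\theta$ and $z,\gamma$ real. By analytic continuation, $\partial_zf=0$ on the whole domain of $f$. By \eqref{dev}, this domain contains the final data of the points near $p_\nu$. This is the second assertion.

For the third one we use the same argument backwards in time, with $\vartheta'$ and the sector $-\theta-\pi\leq\arg\nu\leq-\theta$. This amounts to the symmetry $M\mapsto2\pi-\overline M$, which fixes $\pi+\frac32i\theta$.
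\end{proof}

\section{Scattering at infinity}

The function $F$ does not appear in this section.

\subsection{General properties}

Let $\mathcal A$ be the set of pairs $(u,\mathcal O)$, where $u\cdot u=1$ and $\mathcal O$ is a complex orbit of the inner Kepler problem, subject for $d=3$ to the condition $(C_0-\ell)\cdot u=0$. It has dimension $2d$, while $S$ has dimension $2d+1$. A point of $S$ always includes a choice of the branches of the distances.

\begin{defi}
A point of $S$ is \emph{free} if, on a neighbourhood of it, the solutions exist for all real $\lambda$, the pair formed by $u$ and the inner osculating orbit has limits $A_\pm\in\mathcal A$ as $\lambda\to\pm\infty$, and $A_\pm$ are holomorphic submersions. On the open set of free points, we write $\xi_\pm$ for the line fields $\ker dA_\pm$.
\end{defi}

Let $\mathcal A_0\subset\mathcal A$ be the set where $\mathcal O$ is the image under a complex rotation of a real ellipse with eccentricity in $(0,1)$, and where $(\ell\cdot u)^2\neq\ell\cdot\ell$ if $d=3$. The set $\mathcal A$ is smooth at these points. When $r$ is large, we denote by $v$ the root of $v^2=2\varepsilon$ which is close to $\dot r$, and by $\omega$ the inner mean motion. In this section we put
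$$z=\frac{\omega r}{v}.$$
The variables $(u,\mathcal O,z)$ are local coordinates on $S$, because $G=C_0-\ell$ and the energy determine $\dot y$. Finally we put $x_\perp=x-(x\cdot u)u$.

\begin{thm}\label{born}
Let $C_0$ and $(u,\mathcal O)\in\mathcal A_0$ vary in compact sets. Let $|v|$ be bounded below, with no other condition on the energy, and let $|z|\geq1$, $\Im z\geq|\Re z|$. If $|vz|$ is large enough, the point $(u,\mathcal O,z)$ is free.

If moreover $v\to\infty$ and $z$ stays bounded, then for any holomorphic function $a$ of the inner orbit,
\begin{align}
a_+-a_-&=\frac{\mu_1m_3\omega^2}{2v^3}\left(\int_{\mathbb R}\frac{\{a,Q\}}{(\lambda+z)^3}\,d\lambda+o(1)\right),\label{b1}\\
u_+-u_-&=\frac{3\mu_1m_3\omega^3}{\mu_2v^5}\left(\int_{\mathbb R}\frac{(x\cdot u)\,x_\perp}{(\lambda+z)^4}\,d\lambda+o(1)\right).\label{b2}
\end{align}
The integrals are taken along $\mathcal O$ with $u$ fixed. The estimates are uniform on complex neighbourhoods of fixed size in $(u,\mathcal O,z)$.
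\end{thm}

\begin{proof}
Put
$$w=\frac1{r(v+\dot r)},\qquad\hat u=\frac{\dot y-wu}{v+w}.$$
Along the outer Kepler flow, the numerator and the denominator of $\hat u$ both satisfy $\dot h=-wh/r$. So $\hat u$ is a first integral of this flow; it is the direction of the asymptote. For $G$ and $u$ bounded and $|r|$ large, we have
$$\dot r=v(1+o(1)),\qquad\hat u=u+o(1),\qquad\frac{\partial\hat u}{\partial\dot y}=\frac1v\big(\mathrm{Id}-uu^T+o(1)\big).$$
The first estimate comes from $\dot r^2=v^2+2/r-G\cdot G/(\mu_2r)^2$. The other two follow from it and from the formula for $\hat u$.

Suppose that, up to some time, $|r|\geq\frac12|v/\omega||\lambda+z|$ and $(u,\mathcal O)$ stays near its initial value. By \eqref{quad}, the inner elements have derivatives $O(|r|^{-3})$, while $v$ and $\hat u$ have derivatives $O(|r|^{-4})$. Their total variations tend to $0$ as $vz\to\infty$. Then $dr/d\lambda=(v/\omega)(1+o(1))$. Since $|\lambda|=O(|\lambda+z|)$, this gives
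\begin{equation}\label{line}
r=\frac v\omega(\lambda+z)(1+o(1)).
\end{equation}
So the assumed bounds persist for all real $\lambda$, and the limits $A_\pm$ exist and are holomorphic. They differ from $(u,\mathcal O)$ by $o(1)$ on a neighbourhood of fixed size, so they are submersions.

Finally, \eqref{quad} gives
\begin{align*}
\dot a&=\{a,W\}=\frac{\mu_1m_3}{2r^3}\big(\{a,Q\}+o(1)\big),\\
\dot{\hat u}&=-\frac1{\mu_2}\frac{\partial\hat u}{\partial\dot y}\,\partial_yW=\frac{3\mu_1m_3}{\mu_2vr^4}\big((x\cdot u)x_\perp+o(1)\big).
\end{align*}
We insert \eqref{line} and integrate.
\end{proof}

\subsection{The limit of a wide binary}

We now choose a real pair $(u,\mathcal O)$, where $\mathcal O$ has semi major axis $1$ and eccentricity $e\in(0,1)$. Let $g$ be the argument of its pericenter.
\begin{itemize}
\item For $d=2$, we take $u$ along the major axis, and we put $a=(L,|\ell|,g)$.
\item For $d=3$, we use the Delaunay elements $(L,|\ell|,g,\Theta,\Omega)$ relative to the fixed axis given by this value of $u$. Here $\Theta=|\ell|\cos\iota$, with $\iota$ the inclination, and $\Omega$ is the node. We take $g=\pi/2$ and $\iota>0$ small, and we put $a=(L,|\ell|,g,\Omega)$.
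\end{itemize}
The components of $a$ in \eqref{b1}, and the $d-1$ components orthogonal to $u$ in \eqref{b2}, give $2d$ integrals.

\begin{thm}\label{indep}
For this choice, the $2d$ integrals are linearly independent modulo constants, as functions of $z$ in the upper half plane.
\end{thm}

\begin{proof}
We integrate \eqref{b2} by parts. A linear combination of the integrals then has the form $\int\psi(\lambda)(\lambda+z)^{-3}d\lambda$, where $\psi$ is the corresponding combination of the functions
\begin{equation}\label{funcs}
\{a,Q\},\qquad\tfrac13\,\partial_\lambda\big((x\cdot u)x_\perp\big).
\end{equation}
If $\psi=\sum\psi_ke^{ik\lambda}$, the residue theorem gives
$$\int_{\mathbb R}\frac{\psi(\lambda)}{(\lambda+z)^3}\,d\lambda=i\pi\sum_{k<0}k^2\psi_ke^{-ikz}.$$
Suppose that this is constant in $z$. Then $\psi_k=0$ for $k<0$. So $\psi$ extends to $\Im\lambda>0$, and $\psi-\psi_0=O(e^{-\Im\lambda})$.

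Let $E$ now denote the inner eccentric anomaly. The function $\psi$ is rational in $e^{iE}$. Along $E=\pi+it$ we have $\Im\lambda=t+e\sinh t$, so $\psi-\psi_0$ decays faster than any power of $e^{iE}$ as $t\to+\infty$. Hence $\psi$ is constant.

It remains to show that the functions \eqref{funcs} and $1$ are linearly independent. Put
$$X=\cos E-e,\qquad Y=\sqrt{1-e^2}\,\sin E,\qquad\rho=1-e\cos E,$$
and let $p=1$ if $d=2$, $p=\sin\iota$ if $d=3$. Then $x\cdot u=pX$ and $Q=\rho^2-3p^2X^2$. Up to signs, the components of $x_\perp$ are $Y$ and, if $d=3$, $X\cos\iota$. The brackets of $Q$ with $L$, $|\ell|$, $g$, $\Omega$ are, up to signs, its derivatives in $\lambda$, $g$, $|\ell|$, $\Theta$. After an invertible linear change, the functions \eqref{funcs} become
\begin{align*}
\partial_\lambda Q&=\sin E\,(2e+6p^2X/\rho),&XY&=\sqrt{1-e^2}\,X\sin E,\\
\partial_eQ&=-2X+6p^2X(1+\sin^2E/\rho),&\partial_\lambda(XY)&=\sqrt{1-e^2}\,\frac{2\cos^2E-e\cos E-1}{\rho},
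\end{align*}
together with, for $d=3$,
$$\partial_\lambda(X^2)=-2X\sin E/\rho,\qquad X^2 .$$

We separate the odd and the even functions of $E$. The odd ones are independent because $1$, $X$ and $X/\rho$ are independent. The even ones are rational in $\cos E$. For $d=2$, the functions $\partial_eQ$, $\partial_\lambda(XY)$, $1$ have degrees $2,1,0$ at infinity, so they are independent. For $d=3$, we let $p\to0$, and the even functions tend to $-2X$, $\partial_\lambda(XY)$, $X^2$, $1$. These are independent, since only $\partial_\lambda(XY)$ has a pole at $\rho=0$. So independence holds for small $p$.
\end{proof}

\begin{thm}\label{bracket}
Under the hypotheses of Theorem~\ref{main}, and for small $\nu>0$, the point $p_\nu$ is free. On a dense open subset of a neighbourhood of $p_\nu$, the fields $\xi_\pm$ and their iterated Lie brackets span the tangent space of $S$.
\end{thm}

\begin{proof}
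The rank of the family of iterated brackets does not depend on the local generators of $\xi_\pm$, and it is given by holomorphic minors. If it is maximal at one free point, it is maximal on a dense open subset of the connected component of this point in the free set. We construct such a point, and then we join it to $p_\nu$.

\smallskip
\noindent\emph{A point of maximal rank.} Let $\Lambda$ be large. Dividing the lengths by $\Lambda^2$ and multiplying the velocities by $\Lambda$ sends our level to the level $(\Lambda^2H_0,C_0/\Lambda)$. For $d=3$ we also apply a complex rotation. The group $SO_3(\mathbb C)$ is transitive on each quadric $\{C\cdot C=\mathrm{const}\neq0\}$. As $C_0\neq0$, we can thus replace $C_0/\Lambda$ by
$$\Big(i\sqrt{\Theta^2-|C_0|^2/\Lambda^2},\ 0,\ \Theta\Big),$$
where the third axis is $u$. These transformations preserve free points and the fields $\xi_\pm$.

On the new level the angular momentum is bounded as $\Lambda\to\infty$, and the pair $(u,\mathcal O)$ of Theorem~\ref{indep} belongs to $\mathcal A_0$. The variables $A=(a,u)$ are coordinates on $\mathcal A$ near this pair. Moreover $v^2\sim2\Lambda^2H_0/\mu_2\to\infty$. So Theorem~\ref{born} applies to all $z$ with $|z|\geq1$ and $\Im z\geq|\Re z|$, for either sign of $v$.

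Near $z=2i$, we take $(A_-,z)$ as coordinates on $S$ and we write $A_+=A_-+\Delta(A_-,z)$. Then
$$\xi_-=\partial_z,\qquad\xi_+=\partial_z-\eta\cdot\partial_A,\qquad\eta=\partial_z\Delta-(\partial_A\Delta)\,\eta .$$
Let $D$ be the diagonal matrix formed by the factors in front of the parentheses in \eqref{b1}, \eqref{b2}, evaluated at the base point. As $\Lambda\to\infty$, $D^{-1}\Delta$ converges locally uniformly to a holomorphic map $\Delta_0$. At the chosen pair $(u,\mathcal O)$, the components of $\Delta_0$ are the $2d$ integrals. Since $\eta\to0$, we get $D^{-1}\eta\to\partial_z\Delta_0$, together with all derivatives.

The iterated brackets of $\xi_-$ with $\xi_+-\xi_-$ are the fields $-(\partial_z^k\eta)\cdot\partial_A$, $k\geq0$. By Theorem~\ref{indep}, the vectors $\partial_z^{k+1}\Delta_0$ span $\mathbb C^{2d}$. So the rank is maximal for $\Lambda$ large. We fix such a $\Lambda$ and return to the original level.

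\smallskip
\noindent\emph{A path of free points.} We start from $p_\nu$ and move along the points $(\pi+i\sigma,\nu,\gamma_0)$, $\sigma\geq\frac32\theta$. By Theorem~\ref{integ}(b), their orbits exist for all real $\lambda$. By \eqref{dev} and the Cauchy inequalities, the two limits of $(\varepsilon,\gamma)$ are holomorphic submersions.

These limits are equivalent to $A_\pm$. Indeed, the outer elements determine the direction $u$ of the asymptote. Conversely, $\mathcal O$ determines $\varepsilon$ and $G$, and then $u$ determines the outer eccentricity vector $vu\times G/\mu_2-u$. So all these points are free.

As $\sigma\to\infty$, we have $z\sim i\sigma/\nu$. The inner orbit tends to a real ellipse with energy in $(H_0,0)$. The vector $u$ tends to a vector which is close to $-P$ when $\nu$ is small. By the choice of $\gamma_0$, the limit pair lies in $\mathcal A_0$.

Consider the part of $\mathcal A_0$ where the inner energy is in $(H_0,0)$, with the sense of rotation fixed if $d=2$. On it $v$ is purely imaginary and non zero. This set is connected. For $d=2$ this is clear. For $d=3$, the triples $(L,e,u)$ with $(C_0\cdot u)^2\neq\ell\cdot\ell$ form a connected set. Over each of them, $\ell$ and then the pericenter vary on complex circles, which are connected.

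We can therefore join the limit pair, by a compact path in this set, to the pair used in the first part of the proof. We lift this path to $S$ with $z=iR$. For $R$ large, the lift consists of free points by Theorem~\ref{born}. At its end we decrease $z$ to $2i$, again through free points, and we reach the point of maximal rank.
\end{proof}

\section{Application to the $3$ body problem}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $F$ be a real analytic first integral on a component of the level. By Theorems~\ref{comp} and~\ref{cross}, it extends holomorphically to $B$. By Theorem~\ref{both}, near $p_\nu$ it is a function of $A_+$, and also a function of $A_-$. It is therefore annihilated by $\xi_+$, by $\xi_-$ and by all their brackets. Theorem~\ref{bracket} gives $dF=0$ near $p_\nu$.

Since $B$ is connected, $F$ is constant on $B$. The real points of $B$ form an open subset of a section transverse to the real flow. So $F$ is constant on an open subset of the component, and by analyticity on the whole component.
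\end{proof}

The proof uses $F$ only at states where the third body is far from the binary. Theorem~\ref{main} therefore also holds for first integrals defined only on the connected part of the level where $r_{12}/r_{13}$ is small. The sign of the energy, on the other hand, is essential.

\begin{thm}\label{positive}
If $H_0\geq0$ and $C_0\neq0$, the level $\Sigma(H_0,C_0)$ has a non constant real analytic first integral.
\end{thm}

\begin{proof}
By Sundman's theory \cite{SM}, there is no triple collision, the binary collisions can be regularized analytically, and the solutions then exist for all time. The Lagrange--Jacobi identity gives $\ddot I=4H_0+2U>0$. If $\dot I$ never changed sign, $I$ would be bounded on a half line of time. There $\ddot I$ would be bounded below by a positive constant, which is impossible.

So each orbit crosses the hypersurface $\dot I=0$ exactly once. The crossing is transverse. This remains true at a binary collision, because in the regularized time the derivative of $\dot I$ is $r_{ij}(4H_0+2U)>0$. Hence the minimum of $I$ along the orbit is a real analytic first integral. It is not constant, since the level contains states with $\dot I=0$ and $I$ arbitrarily large.
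\end{proof}

\begin{rem}
For $C_0\neq0$, a level of the planar or spatial problem thus has a real analytic first integral which is not locally constant if and only if $H_0\geq0$. The levels with $C_0=0$ and $H_0\geq0$, which include the level $(0,0)$ left aside in \cite{Co,MPC}, are covered by neither argument: they have no long elliptic excursions, and they have triple collisions.
\end{rem}

\end{document}
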